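\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\e}{\varepsilon}
\newcommand{\Dm}{D_{\max}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\noindent\ignorespaces}

\begin{document}

\title{\bf Coarsening by slow motion\\ for a reaction-diffusion equation with\\ long-range interactions in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
{\small We study the Allen-Cahn equation on the line with an interaction kernel decaying like $|x|^{-1-\sigma}$, for any $\sigma\ge1$. The half-Laplacian is included. Rutenberg and Bray predicted in 1994 that a disordered state forms domains of size $t^{1/(1+\sigma)}$. For random initial data, we prove that the density of transition layers and the energy density are at most $t^{-1/(1+\sigma)}$ times a power of $\log t$, at every large time. For symmetric data, we prove that no larger exponent is possible. The proof uses sub and supersolutions built from moving layers for the equation, and from the gradient and a corrector for its linearization.}

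\medskip
\noindent{\small{\bf AMS Classification:} 35R11, 35K57, 35B40, 35R60, 82C26.}\\
{\small{\bf Keywords:} non-local Allen-Cahn equation, coarsening rate, slow motion, transition layer, random initial data.}

\section{Introduction}

Given $\nu\ge0$ and an even kernel $K>0$ of size $|h|^{-1-\sigma}$ at infinity, let $L$ act on smooth bounded functions by
$$Lg(x)=\nu g''(x)+{\rm P.V.}\int_\R\big(g(x+h)-g(x)\big)K(h)\,dh .$$
Let $W$ be a double-well potential with wells at $\pm1$, and put $f=-W'$. Under assumption (A) below, the two phases are joined by a layer solution:
\begin{equation}\label{layer}
\left\{\begin{array}{l}
L\phi+f(\phi)=0\quad\mbox{on }\R,\\
\phi'>0,\qquad \phi(\pm\infty)=\pm1,\qquad \phi(0)=0.
\end{array}\right.
\end{equation}
Our subject is the long time behavior of
\begin{equation}\label{eq}
\left\{\begin{array}{l}
u_t=Lu+f(u)\quad\mbox{on }(0,+\infty)\times\R,\\
u(0,\cdot)=u_0,
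\end{array}\right.
\end{equation}
for a disordered initial state $u_0$. One expects $u$ to form infinitely many layers of alternating orientations. Two neighbors at distance $d$ attract each other with a speed of order $d^{-\sigma}$, so they annihilate after a time of order $d^{1+\sigma}$. Rutenberg and Bray \cite{RB} predicted that the average distance between layers grows like
\begin{equation}\label{law}
t^\beta\qquad\mbox{with}\qquad \beta=\frac1{1+\sigma}.
\end{equation}

We treat the range $\sigma\ge1$, which starts at the half-Laplacian. For $\sigma>1$ the law \eqref{law} is specific to dimension one. A layer then has finite energy, and its motion is due only to the weak interaction with the other layers. The resulting growth is slower than the curvature-driven law $t^{1/2}$ expected in higher dimensions \cite{BR}.

The main difficulty is that \eqref{law} fails for some initial data. There are periodic stationary solutions (see \cite{GZD} for the fractional Laplacian), and these never coarsen. One has to show that a typical solution does not linger near such states, at any scale.

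\subsection{Statement of the main results}

We work under the following hypotheses.

\medskip
\noindent{\bf (A)}\\
{\bf i) Assumption on the operator}\\
Either $L=-(-\Delta)^{\sigma/2}$ with $1\le\sigma<2$, that is $\nu=0$ and $K(h)=c_\sigma|h|^{-1-\sigma}$, or
$$\left\{\begin{array}{l}
\sigma\ge1,\quad \nu>0,\quad K\in C^1(\R)\mbox{ is even},\\[2pt]
c(1+|h|)^{-1-\sigma}\le K(h)\le C(1+|h|)^{-1-\sigma},\quad |K'(h)|\le C(1+|h|)^{-2-\sigma},
\end{array}\right.$$
for some constants $c,C>0$.\\
{\bf ii) Assumption on the potential}
$$\left\{\begin{array}{l}
W\in C^\infty(\R)\mbox{ is even},\quad W(1)=0,\quad f=-W',\\[2pt]
f>0\mbox{ on }(0,1),\quad f<0\mbox{ on }(1,+\infty),\quad f'(0)>0>f'(1).
\end{array}\right.$$
{\bf iii) Assumption on the initial condition}
$$\left\{\begin{array}{l}
u_0=\sum_{j\in\Z}\xi_j1_{[j,j+1)},\mbox{ where $(\xi_j)$ is a stationary random sequence in }[-1,1],\\[2pt]
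\mbox{the law of $\xi_0$ given $(\xi_j)_{j\ne0}$ has a density bounded by a constant $M$.}
\end{array}\right.$$
The model case is $f(u)=u-u^3$ with independent uniform variables $\xi_j$.

\medskip
For a random function $F$ we write $\langle F\rangle=\E\int_0^1F(x)\,dx$. We also set
$$\Gamma(g)(x)=2\nu g'(x)^2+\int_\R\big(g(x+h)-g(x)\big)^2K(h)\,dh .$$
The density of layers and the energy density are
$$\rho(t)=\big\langle|u_x(t,\cdot)|\big\rangle,\qquad \cE(t)=\Big\langle\frac14\Gamma(u(t,\cdot))+W(u(t,\cdot))\Big\rangle .$$
A transition between the two phases contributes about $2$ to the total variation, so $1/\rho(t)$ measures the size of the domains. Throughout, $a_0=(1+\sigma)(4+3\sigma)$.

\begin{theo}\label{th1}{\bf (The coarsening exponent)}\\
Assume (A).\\
i) There is a constant $C$, depending only on $L$, $f$ and $M$, such that
\begin{equation}\label{upper}
\rho(t)+\cE(t)\le C\,t^{-\beta}(\log t)^{a_0+4}\qquad\mbox{for every }t\ge2 .
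\end{equation}
ii) If moreover $(\xi_j)$ is ergodic and has the same law as $(-\xi_j)$, then
\begin{equation}\label{lower}
\int_1^{+\infty}t^\beta\rho(t)\,\frac{dt}t=\int_1^{+\infty}t^\beta\cE(t)\,\frac{dt}t=+\infty .
\end{equation}
In that case
$$\limsup_{t\to+\infty}\frac{\log\rho(t)}{\log t}=\limsup_{t\to+\infty}\frac{\log\cE(t)}{\log t}=-\frac1{1+\sigma}.$$
\end{theo}

Part i) comes from a deterministic statement. It says that any initial state, even a periodic equilibrium, coarsens at least at the rate \eqref{law}, up to logarithms, after almost every perturbation in one nonnegative direction.

\begin{theo}\label{th2}{\bf (Almost every solution coarsens)}\\
Assume Ai) and Aii). Let $u_0$ and $u_0+\psi$ be measurable functions with values in $[-1,1]$, where $\psi\ge0$ is not almost everywhere zero. For $\theta\in[0,1]$, let $u^\theta$ be the solution with initial datum $u_0+\theta\psi$, and let
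$$N_T(\theta)=\frac1T\int_1^T\int_{-T^\beta}^{T^\beta}|u^\theta_x|\,dx\,dt .$$
There are $c_1=c_1(L,f)>0$ and $T_0=T_0(L,f,\psi)$ such that
\begin{equation}\label{moment}
\int_0^1\exp\big(c_1N_T(\theta)\big)\,d\theta\le\exp\big(2(\log T)^{a_0}\big)\qquad\mbox{for }T\ge T_0 .
\end{equation}
In particular $N_T(\theta)=O((\log T)^{a_0})$ as $T\to+\infty$, for almost every $\theta$.
\end{theo}

\begin{rem}
The bound \eqref{upper} holds at every time, while \eqref{lower} is an averaged statement. It gives $\rho(t)\ge t^{-\beta}(\log t)^{-2}$ along a sequence $t\to+\infty$. We do not prove this reverse inequality at every time, and we do not remove the logarithms. No attempt was made to optimize $a_0$.
\end{rem}

Our control of the motion of the layers follows Gonz\'alez and Monneau \cite{GM}. They trap a solution between sub and supersolutions made of moving layers and a corrector, and they read the speed of the layers from these barriers. We use such barriers for \eqref{eq}, without the corrector, and we treat the linearized equation with the ansatz
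\begin{equation}\label{ansatz}
k(t)\big\{\fa(t,x)\,|u_x|+\fb(t,x)\,\Theta\big\}.
\end{equation}
Here $\fa$ and $\fb$ are weights, $\Theta$ is a corrector, and $k$ grows at a rate proportional to the number of layers. This gives a lower bound for $\partial_\theta u^\theta$. Since $\int_0^1\partial_\theta u^\theta\,d\theta\le2$, there cannot be many layers.

\subsection{Brief review of the literature}

The law \eqref{law} was obtained by scaling arguments and tested numerically in \cite{RB}; see also Bray-Rutenberg \cite{BR} and Lee-Cardy \cite{LC}.

The motion of finitely many layers is well understood. It was derived in \cite{GM} for the half-Laplacian, and in \cite{DPV} for $1<\sigma<2$. Collisions are treated by Patrizi-Valdinoci \cite{PV} and van Meurs-Patrizi \cite{MP}, long time asymptotics by Cozzi-D\'avila-del Pino \cite{CDP}, and interacting fronts in higher dimensions by Hasani-Patrizi \cite{HP}. These works start from prepared data. For the local equation the motion is exponentially slow \cite{CP,FH}, and infinite arrays of layers were studied by Eckmann-Rougemont \cite{ER}.

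The method of Kohn and Otto \cite{KO} shows, for many gradient flows, that coarsening is not too fast on time average. Bounds in the other direction are known for mean-field models; see Gallay-Mielke \cite{GaM} and Conlon \cite{Co}. For the partial differential equations they can hold only for generic data. This is pointed out by Hairer, L\^e and Rosati \cite{HLR}, who describe how fronts first emerge from small random data. For $\sigma\ge1$ we know of no earlier algebraic bound of the type \eqref{upper}, with any exponent.

Besides \cite{GM}, several ideas below have a known origin. Compensating a vertical shift of a layer by a translation goes back to Fife-McLeod \cite{FM}. That stability bounds the total variation in non-local problems is due to Cinti-Serra-Valdinoci \cite{CSV} and Cabr\'e-Cinti-Serra \cite{CCS}, for stationary solutions. Ordered families of data were used by Hirsch \cite{H} to avoid unstable equilibria. Our corrector is an auxiliary function of Bernstein type, as in Cabr\'e-Dipierro-Valdinoci \cite{CDV}. The use of symmetry and ergodicity to exclude freezing is borrowed from zero-temperature spin dynamics; see Nanda-Newman-Stein \cite{NNS}.

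\subsection{Organization of the paper}

Section \ref{s2} fixes the notion of solution and the comparison principle. Section \ref{s3} motivates the ansatz and states the auxiliary results. Section \ref{s4} contains the lower bound for the linearized equation, and Section \ref{s5} deduces Theorems \ref{th1} and \ref{th2} from it. The auxiliary results are proved in Sections \ref{s6} and \ref{s7}, which do not depend on Sections \ref{s4} and \ref{s5}.

\section{Solutions and comparison}\label{s2}

We write $B_r(x)=(x-r,x+r)$ and $B_r=B_r(0)$. Unless stated otherwise, the positive constants $c,C$ depend only on $L$ and $f$.

The kernel $P_t$ of the semigroup $e^{tL}$ satisfies
\begin{equation}\label{heat}
\begin{aligned}
&P_t(x)\ge c(1+|x|)^{-1-\sigma}&&\mbox{for }1\le t\le2,\\
&\int_{|x|\ge r}P_t\le C(1+t)^{1+\sigma}r^{-\sigma}&&\mbox{for }t,r>0.
\end{aligned}
\end{equation}
For the fractional Laplacian this follows from scaling and from the fact that $P_1$ is comparable to $(1+|x|)^{-1-\sigma}$ \cite{BG}. In the other case, $P_t$ is the law of a Gaussian variable plus a Poisson number of independent jumps with density proportional to $K$. The term with one jump gives the first bound, and a union bound over the jumps gives the second.

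For measurable $u_0$ with values in $[-1,1]$, Duhamel's formula gives a unique solution of \eqref{eq}, again with values in $[-1,1]$. It depends monotonically and differentiably on $u_0$. By the usual bootstrap, each derivative of $u$ is bounded on $[1,+\infty)\times\R$, independently of $u_0$. From now on $u$ is such a solution, and
$$w=u_x,\qquad p=|w|,\qquad w_\pm=\max(\pm w,0),\qquad \cP z=z_t-Lz-f'(u)z .$$
Thus $\cP w=0$. Every bounded $v\ge0$ with $\cP v\ge0$ satisfies
\begin{equation}\label{spread}
v(t+h,\cdot)\ge e^{-Ch}P_h*v(t,\cdot).
\end{equation}
For a continuous function $\mu(t)$ we put $\cP_\mu=\cP+\mu$. Time derivatives are always left derivatives.

\begin{defi}\label{def}{\bf (Functions containing $|u_x|$)}\\
Let $z=\fa p+z_0$, where $\fa\ge0$ and $z_0$ are bounded and continuous. Suppose that near $(t,x)$ they are $C^2$ in space and have a left time derivative. Choose $\varsigma=\pm1$ with $\varsigma w(t,x)=p(t,x)$. At this point we set
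$$\cP_\mu z=\cP_\mu(\varsigma\fa w+z_0)-G_\fa,\qquad G_\fa(t,x)=\int_\R\fa(t,y)\,(p-\varsigma w)(t,y)\,K(x-y)\,dy .$$
\end{defi}

The function $p-\varsigma w$ is either $2w_+$ or $2w_-$, so $G_\fa\in[0,+\infty]$.

\begin{pro}\label{comp}{\bf (Comparison principle)}\\
Let $v\ge0$ be a bounded classical solution of $\cP_\mu v\ge0$ on $[t_1,t_2]\times\R$, and let $z$ be as above.\\
i) If $z\le v$ on $[t_1,t]\times\R$ with equality at $(t,x)$, $t>t_1$, then $\cP_\mu z\ge\cP_\mu v$ at $(t,x)$.\\
ii) Suppose that $z\to0$ uniformly as $|x|\to\infty$, that $z\le v$ at time $t_1$, and that $\cP_\mu z\le0$ wherever $z>v$. Then $z\le v$.
\end{pro}

\begin{proof}
In i), the function $y=v-\varsigma\fa w-z_0$ lies above $\fa(p-\varsigma w)\ge0$ and vanishes at $(t,x)$. There we get $y_t\le0$ and $Ly\ge G_\fa$, which is the claim. In ii), take $\Lambda>\sup(f'(u)-\mu)$. If $e^{-\Lambda t}(z-v)$ had a positive maximum $S$, then i) applied to the strict supersolution $v+Se^{\Lambda t}$ would give a contradiction.
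\end{proof}

\section{Preliminary results}\label{s3}

\subsection{Formal ansatz}

This subsection is only a motivation. We look for a growing subsolution of $\cP$, concentrated in $B_R$.

\head{First attempt}
We have $\cP p=-G_1$. Since $|\int_{B_R}w|\le2$, both $w_+$ and $w_-$ carry about half of the variation $V=\int_{B_R}p$ when $V$ is large. Hence $G_1\ge cR^{-1-\sigma}(V-2)$ on $B_R$. This is the growth rate we want, but it is not available far from $B_R$.

\head{Second attempt}
We multiply $p$ by a weight of width $R$. The commutator with $L$ then has size $1/R$ near each layer, which is far larger than $R^{-1-\sigma}$. We therefore make the weight constant across the layer.

Suppose that the nearest other layer is at distance $d\ll R$. The commutator drops to $d^{-\sigma}/R$. By the barriers of \cite{GM}, the layer moves with speed $O(d^{-\sigma})$, so following it costs $d^{-\sigma}/R$ as well. Both errors are smaller than the contribution $d^{-1-\sigma}$ of the neighbor to $G_1$. Errors also occur where $p$ is small, and a corrector is needed to absorb them.

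\subsection{The layer solution and the corrector}

The results of this subsection and the next one are proved in Section \ref{s7}.

\begin{theo}\label{thlayer}{\bf (The layer solution)}\\
Problem \eqref{layer} has a classical solution $\phi$, and $1-|\phi(x)|\le C|x|^{-\sigma}$.
\end{theo}

\begin{theo}\label{thcor}{\bf (The corrector)}\\
There are a smooth function $g_0$ with $g_0(0)>0$ and constants $M_0,C_0>0$, independent of $u$, such that $\Theta=g_0(u)+M_0w^2$ satisfies
$$\cP\Theta\le-4+C_0p\qquad\mbox{on }[1,+\infty)\times\R .$$
\end{theo}

We fix $\delta\in(0,\frac1{10})$ and $\alpha>0$ such that
\begin{equation}\label{delta}
f'(s),\ g_0(s)\ge\alpha\quad\mbox{if }|s|\le2\delta,\qquad f'(s)\le-\alpha\quad\mbox{if }\big||s|-1\big|\le4\delta .
\end{equation}

\subsection{The stable and unstable phases}

All times in this subsection are at least $1$. Since $f$ is odd, each statement also applies to $-u$.

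\begin{lem}\label{phases}{\bf (Behavior away from the layers)}\\
There are constants $r_0,r_1,T_1\ge1$ with the following properties.\\
i) If $h\ge T_1$ and $u(\tau,\cdot)\ge\delta$ on $B_{r_1h}(x)$, then $u(\tau+h,x)>1-\delta$.\\
ii) If $r\ge1$ and $|u|>1-\delta$ on $[t-h,t]\times B_r(x)$, then $p(t,x)\le C(r^{-1}+e^{-\alpha h})$.\\
iii) If $|u|\le2\delta$ on $[\tau,\tau+h]\times B_{r_0}(y)$, then every bounded $v\ge0$ with $\cP v\ge0$ satisfies
$$v(\tau+h+1,x)\ge c\,e^{\alpha h/2}(1+|x-y|)^{-1-\sigma}\inf_{B_{r_0}(y)}v(\tau,\cdot).$$
\end{lem}

We often use i) backward in time:
\begin{equation}\label{back}
\begin{array}{c}
\mbox{if $|u(t,x)|\le1-\delta$ and $h\ge T_1$,}\\
\mbox{then $|u(t-h,y)|\le\delta$ for some $y\in B_{r_1h}(x)$.}
\end{array}
\end{equation}

\begin{lem}\label{life}{\bf (Lifetime of a domain)}\\
If $r$ is large and $u(\tau,\cdot)\ge\delta$ on $B_r$, then $u\ge\frac12$ on $[\tau+T_1,\tau+cr^{1+\sigma}]\times B_{r/8}$.
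\end{lem}

\subsection{The weights}

The two lemmas below are proved in Section \ref{s6}. We write
$$\eta_R(x)=(1+x^2/R^2)^{-\frac{1+\sigma}2},\qquad [L,\fa]F=L(\fa F)-\fa LF .$$
We fix a smooth cut-off $0\le\chi\le1$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$.

\begin{lem}\label{commut}{\bf (Commutator estimate)}\\
Let $R\ge1$. Then $|L\eta_R|\le C\eta_R$. If $|\fa'|+|\fa''|\le\eta_R/R$ on $\R$, then for $t\ge1$
$$|[L,\fa]w(t,x)|\le C\eta_R(x)/R .$$
If in addition $\fa$ is constant on $B_r(x)$ with $1\le r\le R$, the bound improves to $Cr^{-\sigma}\eta_R(x)/R$.
\end{lem}

For large $R$ we set
$$\ell=\log R,\qquad H=\ell^2,\qquad D_*=\ell^3 .$$
The symbol $o(1)$ refers to $R\to\infty$, uniformly in all other variables. A continuous, piecewise $C^1$ function $D(t)$ is an \emph{admissible radius} if $D_*\le D\le R$ and $|D'|\le D/\ell$. Fix a smooth nondecreasing function $Q$ on $(0,+\infty)$ with $Q(s)=s^\sigma$ for $s\le\frac12$ and $Q(s)=1$ for $s\ge1$. To an admissible radius and a center $y$ we associate
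\begin{equation}\label{mq}
m(t)=\Big(\frac{D_*}{D(t)}\Big)^\sigma,\qquad q(t,x)=Q\Big(\frac{8\sqrt{D_*^2+(x-y)^2}}{D(t)}\Big).
\end{equation}

\begin{lem}\label{profile}{\bf (Slowly varying weights)}\\
i) We have $cm\le q\le1$. Moreover $q\le Cm$ if $|x-y|\le D_*$, and $q=1$ if $|x-y|\ge D/8$ or if $D=D_*$.\\
ii) Let $\fb=q$ or $\fb=\eta_Rq$, and let $\|F\|_{C^2(\R)}\le1$. Then
$$|\fb_t|+|L\fb|+|[L,\fb]F|\le o(1)\,\fb .$$
\end{lem}

\section{The instability estimate}\label{s4}

This section proves the following result, which is valid for every solution $u$.

\begin{theo}\label{th3}{\bf (Growth of the linearized flow)}\\
Assume Ai) and Aii). There are $c_1,C_1,R_0>0$ with the following property. Let $\cP v=0$ and $v(0,\cdot)=\psi$, where $\psi\ge0$ is bounded and not almost everywhere zero. For $R\ge R_0$, let $V(t)=\int_{B_R}p(t,x)\,dx$. Then
$$v(t,x)\ge k(t)\,\eta_R(x)\Big(p+\frac{C_1}R\Theta\Big)(t,x)\qquad\mbox{for }t\ge1,\ x\in\R,$$
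where
$$k(t)=c_\psi R^{-1-\sigma}\exp\Big(R^{-1-\sigma}\int_1^t\big(c_1V(\tau)-(\log R)^{a_0}\big)\,d\tau\Big)$$
and $c_\psi>0$ depends only on $L$, $f$ and $\psi$.
\end{theo}

In the proof $R$ is large, and
$$\eta=\eta_R,\quad \e=R^{-1-\sigma},\quad D_0=R^{\beta/2},\quad \Dm=R\,\ell^{-4-3\sigma},\quad \lambda=\Dm^{-1-\sigma}=\e\ell^{a_0}.$$
Thus $H\ll D_*\ll D_0\ll\Dm\ll R$. We put $\mu=k'/k=c_1\e V-\lambda$. Since $p$ is bounded, $|\mu|\le CR^{-\sigma}$.

We use two choices of weights in \eqref{ansatz}. In both, $\fb=C_1\eta q/R$. The \emph{global} choice is $\fa=\eta$ and $q=1$, and it gives
$$Z=\eta\Big(p+\frac{C_1}R\Theta\Big).$$
The \emph{local} choice depends on a point $x_0$, an admissible radius $D\le\Dm$, and two functions $\gamma(t)$, $\kappa(t)$ bounded in absolute value by $\gamma_*=(1+\sigma)D_*/R$. With $\eta_0=\eta(x_0)$, it is
\begin{equation}\label{local}
\fa=e^{-\kappa(t)}\Big\{\eta+\chi\Big(\frac{x-x_0}{D(t)}\Big)\big(\eta_0(1+\gamma(t))-\eta\big)\Big\},
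\end{equation}
and $q$ is given by \eqref{mq} with center $x_0$.

\begin{lem}\label{compute}{\bf (The operator applied to the ansatz)}\\
If $c_1$ is small and $C_1$ is large, both choices satisfy
\begin{equation}\label{main}
\cP_\mu(\fa p+\fb\Theta)\le(\fa_t-\lambda\fa+C_0\fb)\,p-\tfrac12G_\fa-2\fb .
\end{equation}
\end{lem}

\head{Proof of Lemma \ref{compute}}
In both cases $\eta/2\le\fa\le2\eta$ and $|\fa_x|+|\fa_{xx}|\le C\eta/R$. If $q(t,x)<1$, then $|x-x_0|<D/8$, so $\fa$ is constant on $B_{D/8}(x)$. Since $D^{-\sigma}\le Cq$, Lemma \ref{commut} gives $|[L,\fa]w|\le C\eta q/R$ everywhere. We take this constant for $C_1$. By Definition \ref{def},
$$\cP_\mu(\fa p)=(\fa_t+\mu\fa)p-\varsigma[L,\fa]w-G_\fa\le(\fa_t+\mu\fa)p+\fb-G_\fa .$$
For $y\in B_R$ we have $K(x-y)\ge c\e\eta(x)$, and $\int_{B_R}(p-\varsigma w)\ge V-2$. Hence $G_\fa\ge c\e\eta\,(V-2)$. For $c_1$ small we obtain
$$c_1\e V\fa p\le\tfrac12G_\fa+C\e\eta .$$
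Here $\e\eta=o(1)\fb$, because $q\ge c(D_*/R)^\sigma$. Finally, Theorem \ref{thcor} and Lemma \ref{profile} give
$$\cP_\mu(\fb\Theta)=\fb\,\cP\Theta+(\fb_t+\mu\fb)\Theta-[L,\fb]\Theta\le\fb\,(-4+C_0p+o(1)).$$
These three inequalities imply \eqref{main}.\qed

\medskip
We now argue by contradiction. By \eqref{heat} and \eqref{spread}, we can choose $c_\psi$ so that $v/k\ge Z+\eta$ on $[1,2]\times\R$. Let $\Lambda=\sup_{[-1,1]}|f'|$, and for $\e'>0$ let
$$\tilde v=(v+\e'e^{\Lambda t})/k,\qquad\mbox{so that}\quad\cP_\mu\tilde v\ge0 .$$
If Theorem \ref{th3} fails, then $\tilde v<Z$ somewhere, for some $\e'$. As $Z\to0$ at spatial infinity, there is a first contact point $(t_0,x_0)$:
\begin{equation}\label{contact}
t_0>2,\qquad \tilde v\ge Z\quad\mbox{on }[1,t_0]\times\R,\qquad \tilde v(t_0,x_0)=Z(t_0,x_0).
\end{equation}
Proposition \ref{comp} i) and \eqref{main} show that
\begin{equation}\label{slope}
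p(t_0,x_0)\ge2/C_0 .
\end{equation}
We will build a local ansatz that stays below $\tilde v$ and exceeds $Z$ at $(t_0,x_0)$.

\medskip
We say that $u(t,\cdot)$ is \emph{almost monotone} on an interval $I$ if one of the functions $F=\pm u(t,\cdot)$ satisfies $F(x)\le F(y)+\delta$ for all $x<y$ in $I$. Since $u_t$ is bounded, for any small enough constant $h_0\in(0,1)$ we have:
\begin{equation}\label{both}
\begin{array}{c}
\mbox{if $\tau\ge2$ and $u(\tau,\cdot)$ is not almost monotone on $I$,}\\[2pt]
\mbox{then $\int_Iw_\pm(t,\cdot)\ge\delta/2$ for both signs and all $t\in[\tau-h_0,\tau]$.}
\end{array}
\end{equation}
We call a time $\tau\in[1,t_0]$ \emph{active} if $(\tilde v-Z)(\tau,\cdot)\ge\eta_0R^{-3/4}$ on $B_{D_*}(x_0)$. All times in $[1,2]$ are active, and $t_0$ is not.

\begin{pro}\label{active}{\bf (Two sources of active times)}\\
A time $\tau\in[2,t_0]$ is active in each of the following cases.\\
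i) The function $u(\tau,\cdot)$ is not almost monotone on $B_{D_0}(x_0)$.\\
ii) We have $\tau\ge H+2$, and $|u|\le2\delta$ on $[\tau-H-1,\tau-1]\times B_{r_0}(y)$ for some $y\in B_R(x_0)$.
\end{pro}

\head{Proof of Proposition \ref{active}}
{\bf Case i).} Let $\hat\eta=\eta_{D_0}(\cdot-x_0)$, and recall that $D_0^{-1-\sigma}=R^{-1/2}$. By \eqref{both} and \eqref{main},
$$\cP_\mu Z\le C\eta/R-c\,\eta_0R^{-1/2}\hat\eta\qquad\mbox{on }[\tau-h_0,\tau]\times\R .$$
Put $h=t-\tau+h_0$. If $h_0$ is small, Lemma \ref{commut} gives $\cP_\mu(h\hat\eta)\le2\hat\eta$ and $\cP_\mu(h\eta)\ge\eta/2$. So for suitable constants $c',C'>0$, the function
$$Z+h\big(c'\eta_0R^{-1/2}\hat\eta-C'\eta/R\big)$$
is a subsolution of $\cP_\mu$. It lies below $\tilde v$ by \eqref{contact} and Proposition \ref{comp}. At $t=\tau$ this gives the claim.\\
{\bf Case ii).} By \eqref{contact} and \eqref{delta}, we have $\tilde v\ge c\eta_0/R$ on $B_{r_0}(y)$ at time $\tau-H-1$. Apply Lemma \ref{phases} iii) to $k\tilde v$, noting that $H\sup|\mu|=o(1)$. On $B_{D_*}(x_0)$ we get $\tilde v(\tau,\cdot)\ge c\eta_0R^{-2-\sigma}e^{\alpha H/2}$, whereas $Z\le C\eta_0$ there. As $H=(\log R)^2$, the time $\tau$ is active.\qed

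\medskip
Let $t_a\in[2,t_0)$ be the last active time. For $t\in(t_a,t_0]$, let $d(t)$ be the largest $r\le\Dm$ such that $u(t,\cdot)$ is almost monotone on $B_r(x_0)$. Proposition \ref{active} i) gives $d(t)\ge D_0$. For $t\in[t_a+3H,t_0]$ we set
$$\underline d(t)=\inf_{[t-2H,t]}d,\qquad \Omega(t)=\big\{x\in B_{\underline d(t)/2}(x_0):\ |u(t,x)|\le1-\delta\big\}.$$

\begin{lem}\label{one}{\bf (At most one layer)}\\
For $t\in[t_a+3H,t_0]$, the set $\Omega(t)$ has diameter at most $CH$.
\end{lem}

\head{Proof of Lemma \ref{one}}
Let $y$ be the midpoint of two points of $\Omega(t)$. The time $t-H+1$ is not active. By Proposition \ref{active} ii), there are $\tau\in[t-2H,t-H]$ and $y'\in B_{r_0}(y)$ with $|u(\tau,y')|>2\delta$. By almost monotonicity, $|u(\tau,\cdot)|>\delta$ on one component of $B_{\underline d(t)}(x_0)\setminus\{y'\}$. Since $\underline d(t)\gg H$, it follows from \eqref{back} that every point of $\Omega(t)$ on that side of $y'$ is within $2r_1H$ of $y'$. So the two points are within $2r_1H+r_0$ of their midpoint.\qed

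\medskip
We next choose a starting time $t_1$ and a radius $D$. Let $N_a$ be the largest integer $n\ge0$ with $t_0-n\ge t_a+1$, or $N_a=0$ if there is none. Let $I_n=[t_0-n-1,t_0-n]$. For $0\le n<N_a$ and $0\le N\le N_a$, put
$$d_n=\inf_{I_n}d\in[D_0,\Dm],\qquad S_N=\sum_{n<N}(D_*/d_n)^\sigma .$$
{\bf Case 1: $S_{N_a}\le1$.} We take $N=N_a$ and $t_1=t_a$.\\
{\bf Case 2: $S_{N_a}>1$.} We take the least $N$ with $S_N>1$, and $t_1=t_0-N-1\ge t_a$.

\smallskip
In both cases $S_N\le2$, and the intervals $I_n$ with $n<N$ cover $[t_1+2,t_0]$. On $[t_1,t_0]$ define
$$D(t)=\min\Big\{D_*e^{(t-t_1-5H)_+/\ell},\ \min_{n<N}\frac{d_n}8\,e^{({\rm dist}(t,I_n)-4H)_+/\ell}\Big\}.$$
This is an admissible radius with $D\le\Dm$, and
\begin{equation}\label{radius}
\left\{\begin{array}{ll}
D(t)=D_*&\mbox{for }t\le t_1+5H,\\[2pt]
8D(t)\le d(\tau)&\mbox{for }\tau\in[t_1+2,t_0]\mbox{ with }|t-\tau|\le4H .
\end{array}\right.
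\end{equation}
Bounding a maximum by a sum, we also find
\begin{equation}\label{intm}
\int_{t_1}^{t_0}m\,dt\le CH(1+S_N)\le C\ell^2 .
\end{equation}

In the next proposition the distant layers play the role of the exterior stress in \cite{GM}. This stress is at most of order $m(t)$, so \eqref{intm} bounds the displacement of the layer.

\begin{pro}\label{slow}{\bf (Slow motion of the layer)}\\
Suppose that $t_0>t_1+5H$. Then $\Omega(t)\subset B_{C\ell^2}(x_0)$ for $t\in[t_1+3H,t_0]$. Moreover
\begin{equation}\label{decay}
p(t,x)\le\frac C{|x-x_0|}\qquad\mbox{if }t\in[t_1+5H,t_0]\mbox{ and }\frac{D_*}4\le|x-x_0|\le\frac{D(t)}2 .
\end{equation}
\end{pro}

\head{Proof of Proposition \ref{slow}}
Let $t_2=t_1+3H$. Let $\mathcal T$ be the set of $\tau\in[t_2,t_0]$ such that $|u(\tau,y)|\le\delta$ for some $y\in B_{D_*}(x_0)$.

\head{Step 1: sub and supersolutions}
Let $\tau\in\mathcal T$, with $y$ as above. We claim that
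\begin{equation}\label{trap}
\Omega(t)\subset B_{C\ell^2}(y)\qquad\mbox{for }t\in[\tau,t_0].
\end{equation}
By Lemma \ref{one}, $|u(\tau,\cdot)|>1-\delta$ on $B_{\underline d(\tau)/2}(x_0)\setminus B_{CH}(y)$. The signs on the two sides are opposite, since otherwise almost monotonicity would give $|u(\tau,y)|\ge1-2\delta$. By symmetry we assume that $u$ is positive on the right.

Let $\hat D(t)=\min\{D(t),D_*e^{(t-\tau)/\ell}\}$. Let $\hat m,\hat q$ be given by \eqref{mq} for this admissible radius and the center $y$. We define
$$u^\pm(t,x)=\phi\big(x-y\pm\zeta(t)\big)\pm2\delta\hat q(t,x),\qquad \zeta(t)=C_2\Big(H+\int_\tau^t\hat m\Big),$$
with $C_2$ large. By \eqref{intm}, $\zeta\le C\ell^2$. By \eqref{radius}, the interval $|x-y|\le\hat D(t)$ lies in $B_{\underline d(t)/2}(x_0)$. We will show that
\begin{equation}\label{between}
u^-<u<u^+\qquad\mbox{for }|x-y|\le\hat D(t),\quad t\in[\tau,t_0].
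\end{equation}
This holds at $t=\tau$, because $\hat q(\tau,\cdot)=1$ and $\zeta(\tau)=C_2H$.

Suppose that the weak form of \eqref{between} holds at a time $t$. Then $u(t,\cdot)$ vanishes somewhere in $B_{\zeta+C}(y)$, and Lemma \ref{one} gives \eqref{trap} at that time. On the set $\hat D/8\le|x-y|\le\hat D$ we therefore have $u>1-\delta$ on the right and $u<-1+\delta$ on the left. As $\hat q=1$ there, both inequalities are strict on this set.

So a first contact can only occur at a point with $|x-y|<\hat D/8$. Say that $u=u^-$ there; the other case is symmetric. At this point $(u-u^-)_t\le0$ and $L(u-u^-)\ge-C\hat D^{-\sigma}$. Hence
\begin{equation}\label{touch}
u^-_t-Lu^--f(u^-)\ge-C\hat D^{-\sigma}\ge-o(1)\,\hat q .
\end{equation}
On the other hand, with $\phi$ evaluated at $x-y-\zeta$, equation \eqref{layer} and Lemma \ref{profile} give
$$u^-_t-Lu^--f(u^-)=-C_2\hat m\,\phi'+f(\phi)-f(\phi-2\delta\hat q)+o(1)\,\hat q .$$
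If $|\phi|\ge1-\delta$, this is at most $-\alpha\delta\hat q$ by \eqref{delta}. If $|\phi|<1-\delta$, then $\phi'\ge c$ and $|x-y|\le D_*$, so that $\hat q\le C\hat m$. The expression is then at most $-\hat q$, provided that $C_2$ is large. Both cases contradict \eqref{touch}. This proves \eqref{between} and \eqref{trap}.

\head{Step 2: going back in time}
By \eqref{slope} and Lemma \ref{phases} ii), there are $t'\in[t_0-H,t_0]$ and $x'\in\Omega(t')$ with $|x'-x_0|\le C$. By \eqref{back}, $t'-h\in\mathcal T$ for all $h\in[T_1,2T_1]$.

Let $\tau\in\mathcal T$ with $\tau\le t'$, and let $y$ be a corresponding point. Using \eqref{trap} at time $t'$, we get $|y-x_0|\le C\ell^2\ll D_*$. By \eqref{back} again, $\tau-h\in\mathcal T$ whenever $h\in[T_1,2T_1]$ and $\tau-h\ge t_2$.

The number $t'-t_2\ge H$ is a sum of elements of $[T_1,2T_1]$. Hence $t_2\in\mathcal T$, with a point $y$ such that $|y-x_0|\le C\ell^2$. Now \eqref{trap} with $\tau=t_2$ is the first assertion.

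\head{Step 3: the gradient bound}
Let $(t,x)$ be as in \eqref{decay}. For $\tau\in[t-H,t]$ we have $\underline d(\tau)\ge8D(t)$ by \eqref{radius}. So the first assertion gives $|u|>1-\delta$ on $[t-H,t]\times B_{|x-x_0|/2}(x)$. We conclude by Lemma \ref{phases} ii), since $e^{-\alpha H}\le1/R$.\qed

\medskip
It remains to choose $\kappa$ and $\gamma$ in \eqref{local}. Let
$$g(t)=\min_\pm\int_{B_R(x_0)}\frac{w_\pm(t,y)}{(D(t)+|y-x_0|)^{1+\sigma}}\,dy ,$$
and define
$$\kappa(t)=\frac{C_3}R\int_{t_1}^tm,\qquad \gamma(t)=\min\Big\{\gamma_*,\ \gamma(t_1)+c_3\int_{t_1}^t(g+\lambda)\Big\}.$$
We take $\gamma(t_1)=\gamma_*$ in Case 1 and $\gamma(t_1)=-\gamma_*$ in Case 2. By \eqref{intm}, $\kappa=o(1)\gamma_*$. Let $\tilde Z=\fa p+\fb\Theta$ be the resulting local ansatz.

\begin{pro}\label{init}{\bf (Subsolution at the starting time)}\\
We have $\tilde Z\le\tilde v$ at $t=t_1$, and also for $t\in[t_1,t_0]$ and $|x-x_0|\ge D(t)/2$.
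\end{pro}

\head{Proof of Proposition \ref{init}}
For $|x-x_0|\ge D/2$ we have $q=1$ and $\fa\le\eta$, so $\tilde Z\le Z\le\tilde v$. At time $t_1$ we have $D=D_*$, $q=1$ and $\kappa=0$. Therefore
$$\tilde Z-Z=\chi\Big(\frac{x-x_0}{D_*}\Big)\big(\eta_0(1+\gamma(t_1))-\eta\big)\,p .$$
In Case 1 this is at most $C\eta_0D_*/R$ and is supported in $B_{D_*}(x_0)$, and $t_1$ is active. In Case 2 it is nonpositive, because $|\eta'|\le(1+\sigma)\eta/R$.\qed

\begin{pro}\label{later}{\bf (Subsolution for later times)}\\
If $C_3$ is large and $c_3$ is small, then $\cP_\mu\tilde Z\le0$ for $t\in(t_1,t_0]$ and $|x-x_0|<D(t)/2$.
\end{pro}

\head{Proof of Proposition \ref{later}}
We use \eqref{main}. With $\chi$ evaluated at $(x-x_0)/D$,
$$\fa_t=-\kappa'\fa+e^{-\kappa}\chi\,\eta_0\gamma'+e^{-\kappa}(\partial_t\chi)\big(\eta_0(1+\gamma)-\eta\big).$$
In the region considered, $G_\fa\ge c\eta_0g$ and $\fa\ge c\eta_0$. As $p$ is bounded, a small $c_3$ gives
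$$e^{-\kappa}\chi\,\eta_0\gamma'p\le\tfrac12G_\fa+\lambda\fa p .$$
The last term of $\fa_t$ vanishes unless $t>t_1+5H$ and $|x-x_0|\ge D/4$. In that region it is at most $C\eta D/(\ell R)$, while $q=1$ and $p\le C/D$ by \eqref{decay}. Its product with $p$ is thus $o(1)\fb$. We are left with
$$\cP_\mu\tilde Z\le(C_0\fb-\kappa'\fa)\,p-\fb .$$
If $|x-x_0|\le D_*$, then $q\le Cm$, so $C_0\fb\le\kappa'\fa$ for $C_3$ large. If $|x-x_0|>D_*$, then $D>D_*$ and hence $t>t_1+5H$. In this case $C_0p\le1$ by \eqref{decay}.\qed

\head{Proof of Theorem \ref{th3}}
{\bf Step 1: $\gamma(t_0)=\gamma_*$}\\
Only Case 2 needs a proof. We claim that for each $n<N$,
$$\int_{I_n\cup I_{n+1}}(g+\lambda)\,dt\ge c\,d_n^{-1-\sigma}.$$
If $d_n=\Dm$, this follows from the definition of $\lambda$. Otherwise there is $\tau\in I_n$ such that $u(\tau,\cdot)$ is not almost monotone on $B_{2d_n}(x_0)$. Since $D\le d_n$ on $I_n\cup I_{n+1}$, we get $g\ge cd_n^{-1-\sigma}$ on $[\tau-h_0,\tau]$ from \eqref{both}. This proves the claim. Summing over $n$ and using $S_N>1$,
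$$\int_{t_1}^{t_0}(g+\lambda)\,dt\ge\frac{c\,S_N}{D_*^\sigma\Dm}\ge\frac{c\,\ell^4}R\gg\gamma_* .$$
{\bf Step 2: conclusion}\\
Propositions \ref{init}, \ref{later} and \ref{comp} give $\tilde Z\le\tilde v$ on $[t_1,t_0]\times\R$. By Step 1,
$$\fa(t_0,x_0)=e^{-\kappa(t_0)}\eta_0(1+\gamma_*)\ge\eta_0(1+\gamma_*/2).$$
With \eqref{slope} we obtain
$$(\tilde v-Z)(t_0,x_0)\ge(\tilde Z-Z)(t_0,x_0)\ge\eta_0\Big(\frac{\gamma_*}{C_0}-\frac CR\Big)>0 .$$
This contradicts \eqref{contact}.\qed

\section{The coarsening results: proof of Theorems \ref{th1} and \ref{th2}}\label{s5}

\head{Proof of Theorem \ref{th2}}
The function $v=\partial_\theta u^\theta$ solves the equation linearized at $u^\theta$, with initial datum $\psi$. Moreover
\begin{equation}\label{budget}
\int_0^1v(t,x)\,d\theta=u^1(t,x)-u^0(t,x)\le2 .
\end{equation}
Apply Theorem \ref{th3} with $R=T^\beta$, so that $R^{-1-\sigma}=1/T$. Integration over $B_R$ gives $\int_{B_R}v\ge k(cV-C)$. For $T$ large it follows that
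$$k'=\frac kT\big(c_1V-(\log R)^{a_0}\big)\le\frac CT\int_{B_R}v\,dx .$$
By \eqref{budget}, $\int_0^1k(T)\,d\theta\le k(1)+CR$, where $k(1)=c_\psi/T$ does not depend on $\theta$. Dividing by $k(1)$,
$$\int_0^1\exp\big(c_1N_T(\theta)-(\log T)^{a_0}\big)\,d\theta\le1+CT^2/c_\psi .$$
This implies \eqref{moment}. By Markov's inequality and the Borel-Cantelli lemma, for almost every $\theta$ we have $c_1N_T\le3(\log T)^{a_0}$ for all large $T$ of the form $2^j$. Finally, $N_T\le2N_{2^j}$ when $2^{j-1}\le T\le2^j$.\qed

\head{Proof of Theorem \ref{th1}}
Constants may now depend on $M$. In Steps 1 to 3, $T$ is large. By stationarity, the averages $\langle\cdot\rangle$ are invariant under all real translations, so we may integrate by parts in them.

\head{Step 1: the time average of $\rho$}
Condition on $(\xi_j)_{j\ne0}$ and write $\xi_0=2\theta-1$. This is the setting of Theorem \ref{th2} with $\psi=2\cdot1_{[0,1)}$, and $\theta$ has a density bounded by $2M$. Jensen's inequality and \eqref{moment} give $\E N_T\le C(\log T)^{a_0}$. By stationarity,
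\begin{equation}\label{avrho}
\int_1^T\rho\,dt\le C\,T^{1-\beta}(\log T)^{a_0}.
\end{equation}
From \eqref{budget} we also get $\E\,v(t,x)\le4M$ for $v=\partial_\theta u$.

\head{Step 2: the set where $u$ is far from the wells}
Let $H=(\log T)^2$, $t\in[T/2,T]$, $x\in[0,1]$ and $B=B_{2r_1H}(x)$. Suppose that $|u(t,x)|\le1-\delta$. By \eqref{back}, at each time in $[t-2H,t-H]$ there is a point of $B$ where $|u|\le\delta$. So one of two events occurs.

The first is that the oscillation of $u$ on $B$ exceeds $\delta$ at one of these times. Then $\int_{t-3H}^t\int_Bp\ge c$, because $u_t$ is bounded. This has probability at most $CH\int_{t-3H}^t\rho$.

The second is that $|u|\le2\delta$ on $[t-2H,t-H]\times B$. Apply Theorem \ref{th3} with $R=T$, for which $k\ge cT^{-1-\sigma}$ on $[1,T]$. By \eqref{delta}, it gives $v(t-2H,\cdot)\ge cT^{-2-\sigma}$ on $B$. Lemma \ref{phases} iii) then gives $v(t-H+1,x)\ge T$. This has probability at most $4M/T$.

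Integrating in $t$ and $x$ and using \eqref{avrho}, we obtain
\begin{equation}\label{avn}
\int_{T/2}^T\big\langle1_{\{|u|\le1-\delta\}}\big\rangle\,dt\le C\,T^{1-\beta}(\log T)^{a_0+4}.
\end{equation}

\head{Step 3: proof of \eqref{upper}}
Since $u$ and $w$ are bounded,
$$\big\langle(u(t,\cdot+h)-u(t,\cdot))^2\big\rangle\le C\min\{h^2\rho,\ |h|\rho,\ 1\}.$$
Splitting the integral in $h$ at $|h|=1$ and $|h|=T$, and using $\sigma\ge1$, we get
$$\langle\Gamma(u)\rangle\le C\rho\log T+C/T .$$
Next, $W(s)\le Csf(s)+C1_{\{|s|\le1-\delta\}}$ on $[-1,1]$, and the equation gives
$$\langle uf(u)\rangle=\frac12\langle\Gamma(u)\rangle+\frac12\frac d{dt}\langle u^2\rangle .$$
Together with \eqref{avrho} and \eqref{avn}, these relations yield
$$\int_{T/2}^T\cE\,dt\le C\,T^{1-\beta}(\log T)^{a_0+4}.$$
As $\cE'=-\langle u_t^2\rangle\le0$, the bound on $\cE(T)$ follows.

For a smooth convex function $\Phi$ we have $\partial_t\Phi(w)\le L\Phi(w)+f'(u)w\Phi'(w)$. We average and let $\Phi$ tend to the absolute value. Since $f'(u)p\le-\alpha p+CW(u)$, we get $\rho'\le-\alpha\rho+C\cE$, and so
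\begin{equation}\label{rhoE}
\rho(t)\le Ce^{-\alpha t}+C\int_1^te^{-\alpha(t-\tau)}\cE(\tau)\,d\tau .
\end{equation}
This proves \eqref{upper} for large times. On bounded time intervals it follows from the bounds on the derivatives of $u$.

\head{Step 4: proof of \eqref{lower}}
By \eqref{rhoE} it is enough to treat $\rho$. Suppose that its integral in \eqref{lower} is finite. Then there are times $\tau_j\in[4^j,2\cdot4^j]$ with $\sum_j4^{j\beta}\rho(\tau_j)<\infty$. Let $R_j=A\,4^{j\beta}$, where $A$ is so large that the lifetime $cR_j^{1+\sigma}$ of Lemma \ref{life} exceeds $\tau_{j+2}$.

By the Borel-Cantelli lemma, almost surely the oscillation of $u(\tau_j,\cdot)$ on $B_{R_j}$ is at most $\delta$ for all large $j$. Since $\cE(\tau_j)\to0$, Fatou's lemma shows that almost surely $\max_{[0,1]}|u(\tau_j,\cdot)|\ge\frac12$ for infinitely many $j$.

Fix such a large $j$. There is a sign $\varsigma$ with $\varsigma u(\tau_j,\cdot)\ge\delta$ on $B_{R_j}$. Lemma \ref{life} gives $\varsigma u\ge\frac12$ on $[\tau_{j+1},\tau_{j+2}]\times B_{R_j/8}$. The oscillation bound then gives $\varsigma u(\tau_{j+1},\cdot)\ge\delta$ on $B_{R_{j+1}}$. By induction, almost surely one of the two disjoint events
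$$\Big\{\liminf_{t\to+\infty}\big(\pm u(t,x)\big)\ge\tfrac12\ \mbox{ for all }x\in\Z\Big\}$$
occurs. By symmetry, each has probability $\frac12$. But each is invariant under shifts of $(\xi_j)$, which contradicts ergodicity.

The last assertion of the theorem follows from \eqref{upper} and \eqref{lower}.\qed

\section{Results on the operator and the weights}\label{s6}

We will use the inequality
\begin{equation}\label{conv}
\int_{|h|\ge r}\frac{\eta_R(x+h)}{|h|^{1+\sigma}}\,dh\le Cr^{-\sigma}\eta_R(x)\qquad\mbox{for }1\le r\le R .
\end{equation}
To check it, note that $\eta_R(x+h)\le C\eta_R(x)$ when $|h|\le(R+|x|)/2$. For the other values of $h$ we have $|h|^{-1-\sigma}\le CR^{-1-\sigma}\eta_R(x)$, and $\int\eta_R\le CR$. We will also use
\begin{equation}\label{formula}
[L,\fa]F(x)=\nu(2\fa'F'+\fa''F)(x)+{\rm P.V.}\int_\R\big(\fa(x+h)-\fa(x)\big)F(x+h)K(h)\,dh .
\end{equation}
Since $K$ is even, the local term and the part $|h|\le1$ of the integral are bounded by
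\begin{equation}\label{near}
C\|F\|_{C^2}\sup_{B_1(x)}(|\fa'|+|\fa''|).
\end{equation}

\subsection{Proof of Lemma \ref{commut}}

The bound on $L\eta_R=[L,\eta_R]1$ follows from \eqref{conv} and \eqref{near}.

Now take $F=w$. The quantity \eqref{near} is at most $C\eta_R(x)/R$, and it vanishes if $\fa$ is constant on $B_r(x)$. It remains to estimate the integral over $|h|\ge r$, where $r=1$ for the first assertion. We write $w(t,x+h)=\partial_hu(t,x+h)$ and integrate by parts. As $|u|\le1$, this integral is bounded by a constant times
$$\sum_\pm|\fa(x\pm r)-\fa(x)|+\int_{|h|\ge r}\Big(\frac{|\fa'(x+h)|}{|h|^{1+\sigma}}+\frac{|\fa(x+h)-\fa(x)|}{|h|^{2+\sigma}}\Big)dh .$$
We express $\fa(x+h)-\fa(x\pm r)$ as an integral of $\fa'$. By Fubini's theorem, the last term is then controlled by the first two. The first is at most $C\eta_R(x)/R$ when $r=1$, and it is zero when $\fa$ is constant on $B_r(x)$. The second is at most $Cr^{-\sigma}\eta_R(x)/R$ by \eqref{conv}.\qed

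\subsection{Proof of Lemma \ref{profile}}

The function $Q(s)$ is comparable to $\min(s,1)^\sigma$, which gives i). Moreover $|sQ'|+|s^2Q''|\le CQ$. Hence both choices of $\fb$ satisfy
$$|\fb_t|\le\frac C\ell\,\fb,\qquad |\fb_x|+|\fb_{xx}|\le\frac C{D_*}\,\fb,$$
$$\fb(t,x+h)\le C\Big(1+\frac{|h|}{D_*}\Big)^\sigma\fb(t,x)\qquad\mbox{for }|h|\le R .$$
By \eqref{formula} and \eqref{near}, it suffices to bound $\int_{|h|\ge1}|\fb(t,x+h)-\fb(t,x)|K(h)\,dh$. The range $|h|\le D_*$ contributes at most $C\fb D_*^{-1}\log D_*$. The range $D_*\le|h|\le R$ contributes at most $C\fb\,\ell D_*^{-\sigma}$. The range $|h|\ge R$ contributes at most $CR^{-\sigma}\fb/q\le C\fb D_*^{-\sigma}$, by \eqref{conv} and i). Since $D_*=\ell^3$ and $\sigma\ge1$, all three are $o(1)\fb$.\qed

\section{Results on the layer solution, the corrector and the phases}\label{s7}

\subsection{Proof of Theorem \ref{thlayer}}

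For the fractional Laplacian, Cabr\'e and Sire \cite{CS} prove that a solution with $\phi'>0$ and $\phi(\pm\infty)=\pm1$ exists whenever $W'(\pm1)=0$ and $W>W(1)=W(-1)$ on $(-1,1)$.

For $\nu>0$ we use a theorem of Chen \cite[Section 5]{Ch}. If $f$ is bistable with three simple zeros, and $K\ge0$ is $C^1$ with $K,K'\in L^1(\R)$, then \eqref{eq} has a traveling wave from $-1$ to $1$ whose profile has positive derivative. The speed of such a wave is unique. As $f$ is odd, $-\phi(-x)$ is a profile for the opposite speed, so the speed is zero.

In both cases, \eqref{delta} shows that $y=1-\phi$ satisfies
$$(\alpha-L)y=\alpha y-f(\phi)\le C1_{(-\infty,x_1]}$$
for some $x_1$. Hence, by \eqref{heat},
$$y(x)\le C\int_0^{+\infty}e^{-\alpha t}\int_{z\ge x-x_1}P_t(z)\,dz\,dt\le Cx^{-\sigma}\qquad\mbox{for large }x .$$
The behavior at $-\infty$ is obtained in the same way.\qed

\subsection{Proof of Theorem \ref{thcor}}

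Let $g_1(s)=f'(s)-M_1sf(s)$. Then $g_1(0)>0$ and
$$g_1'f-f'g_1=ff''-(f')^2-M_1f^2 .$$
The zeros of $f$ are simple. So for $M_1$ large, this is at most $-2c_0<0$ on $[-1,1]$. Taylor's formula gives $|Lg_1(u)-g_1'(u)Lu|\le C_4\Gamma(u)$. Therefore
\begin{equation}\label{bern}
\cP\big(g_1(u)\big)\le-2c_0+C_4\Gamma(u),\qquad \cP(w^2)=f'(u)w^2-\Gamma(w).
\end{equation}
Choose $r$ so that $4C_4\int_{|h|>r}K\le c_0$. For $|h|\le r$, omitting the time variable,
$$\big(u(x+h)-u(x)\big)^2\le2h^2w(x)^2+2h\int_0^h\big(w(x+y)-w(x)\big)^2dy .$$
Under Ai) we have $\int_{|y|<|h|<r}|h|K(h)\,dh\le CK(y)$ for $0<|y|<r$. Integrating against $K$, we find
$$C_4\Gamma(u)\le c_0+M_2\big(w^2+\Gamma(w)\big)$$
for some constant $M_2$. With \eqref{bern}, this gives
$$\cP\big(g_1(u)+M_2w^2\big)\le-c_0+Cw^2\le-c_0+Cp .$$
It remains to multiply by $4/c_0$.\qed

\subsection{Proof of Lemma \ref{phases}}

\emph{Part i).} Let $Y'=f(Y)$ with $Y(0)=\delta$, and choose $T_1\ge1$ with $Y(T_1)\ge1-\delta/2$. If $u(\tau,\cdot)\ge\delta$ on $B_{r_1}(x)$, the linear equation satisfied by $Y-u$ gives
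$$Y(h)-u(\tau+h,x)\le2e^{Ch}\int_{|z|\ge r_1}P_h(z)\,dz .$$
By \eqref{heat}, for $r_1$ large we get $u(\tau+h,x)>1-\delta$ for $h\in[T_1,2T_1]$. Any $h\ge T_1$ is a sum of at most $h$ numbers in $[T_1,2T_1]$, and we iterate.

\medskip
\noindent\emph{Part ii).} Let $\chi_r=\chi((\cdot-x)/r)$. Lemma \ref{commut}, translated and with $R=r$, gives $|\cP(\chi_rw)|=|[L,\chi_r]w|\le C/r$. On the support of $\chi_r$ we have $f'(u)\le-\alpha$. The maximum principle then gives $|\chi_rw|\le C(e^{-\alpha h}+1/r)$ at time $t$.

\medskip
\noindent\emph{Part iii).} Let $F(x)=\cos\frac{\pi(x-y)}{2r_0}$ on $B_{r_0}(y)$, extended by zero. On $B_{2r_0}(y)$ this function lies above the cosine. Hence for $x\in B_{r_0}(y)$ and all $z\in\R$,
$$F(x+z)+F(x-z)-2F(x)\ge-C\min\{z^2/r_0^2,1\}\,F(x).$$
For $r_0$ large it follows that $LF\ge-\frac\alpha2F$ on $B_{r_0}(y)$. By \eqref{delta}, $e^{\alpha(t-\tau)/2}F$ is a subsolution of $\cP$ wherever it is positive, for $t\in[\tau,\tau+h]$. Proposition \ref{comp} gives
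$$v(\tau+h,\cdot)\ge e^{\alpha h/2}F\inf_{B_{r_0}(y)}v(\tau,\cdot).$$
We conclude with \eqref{spread} and \eqref{heat}.\qed

\subsection{Proof of Lemma \ref{life}}

Let $\tau'=\tau+T_1$. By Lemma \ref{phases} i), $u(\tau',\cdot)>1-\delta$ on $B_{r/2}$. Following \cite{GM}, we superpose two moving layers:
$$\underline u(t,x)=\phi(\zeta(t)+x)+\phi(\zeta(t)-x)-1-y(t),$$
$$y(t)=2\delta e^{-\alpha(t-\tau')/2}+C_5r^{-\sigma},\qquad \zeta'=-C_6y,\qquad \zeta(\tau')=r/4 .$$
Once $C_5$ and $C_6$ are fixed, for $c$ small and $r$ large we have $y\le3\delta$ and $\zeta\ge r/6$ up to time $\tau+cr^{1+\sigma}$. At time $\tau'$ we have $\underline u\le1-2\delta$ everywhere and $\underline u\le-1$ outside $B_{r/2}$. Thus $\underline u\le u$ at that time.

By symmetry, consider $x\ge0$. Theorem \ref{thlayer} gives $1-\phi(\zeta+x)\le Cr^{-\sigma}$. With $\phi$ evaluated at $\zeta-x$, we obtain
$$\underline u_t-L\underline u-f(\underline u)\le-C_6y\,\phi'+\frac\alpha2y+f(\phi)-f(\phi-y)+Cr^{-\sigma}.$$
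Where $|\phi|\ge1-\delta$, we have $f(\phi)-f(\phi-y)\le-\alpha y$, and the right hand side is nonpositive for $C_5$ large. Elsewhere $\phi'\ge c$, and it is nonpositive for $C_6$ large. By comparison, $u\ge\underline u$. On $B_{r/8}$ this gives $u\ge2\phi(r/24)-1-3\delta\ge\frac12$.\qed

\begin{thebibliography}{99}

\bibitem{BG} R.~M. Blumenthal and R.~K. Getoor. Some theorems on stable processes. {\em Trans. Amer. Math. Soc.}, 95:263--273, 1960.

\bibitem{BR} A.~J. Bray and A.~D. Rutenberg. Growth laws for phase ordering. {\em Phys. Rev. E}, 49:R27--R30, 1994.

\bibitem{CCS} X.~Cabr\'e, E.~Cinti, and J.~Serra. Stable solutions to the fractional Allen-Cahn equation in the nonlocal perimeter regime. arXiv:2111.06285.

\bibitem{CDV} X.~Cabr\'e, S.~Dipierro, and E.~Valdinoci. The Bernstein technique for integro-differential equations. {\em Arch. Ration. Mech. Anal.}, 243:1597--1652, 2022.

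\bibitem{CS} X.~Cabr\'e and Y.~Sire. Nonlinear equations for fractional Laplacians II: existence, uniqueness, and qualitative properties of solutions. {\em Trans. Amer. Math. Soc.}, 367:911--941, 2015.

\bibitem{CP} J.~Carr and R.~L. Pego. Metastable patterns in solutions of $u_t=\epsilon^2u_{xx}-f(u)$. {\em Comm. Pure Appl. Math.}, 42:523--576, 1989.

\bibitem{Ch} X.~Chen. Existence, uniqueness, and asymptotic stability of traveling waves in nonlocal evolution equations. {\em Adv. Differential Equations}, 2:125--160, 1997.

\bibitem{CSV} E.~Cinti, J.~Serra, and E.~Valdinoci. Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. {\em J. Differential Geom.}, 112:447--504, 2019.

\bibitem{Co} J.~G. Conlon. Bounds on coarsening rates for the Lifschitz-Slyozov-Wagner equation. arXiv:0911.4935.

\bibitem{CDP} M.~Cozzi, J.~D\'avila, and M.~del Pino. Long-time asymptotics for evolutionary crystal dislocation models. {\em Adv. Math.}, 371:107242, 2020.

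\bibitem{DPV} S.~Dipierro, G.~Palatucci, and E.~Valdinoci. Dislocation dynamics in crystals: a macroscopic theory in a fractional Laplace setting. {\em Comm. Math. Phys.}, 333:1061--1105, 2015.

\bibitem{ER} J.-P. Eckmann and J.~Rougemont. Coarsening by Ginzburg-Landau dynamics. {\em Comm. Math. Phys.}, 199:441--470, 1998.

\bibitem{FM} P.~C. Fife and J.~B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. {\em Arch. Ration. Mech. Anal.}, 65:335--361, 1977.

\bibitem{FH} G.~Fusco and J.~K. Hale. Slow-motion manifolds, dormant instability, and singular perturbations. {\em J. Dynam. Differential Equations}, 1:75--94, 1989.

\bibitem{GaM} Th.~Gallay and A.~Mielke. Convergence results for a coarsening model using global linearization. {\em J. Nonlinear Sci.}, 13:311--346, 2003.

\bibitem{GM} M.~d.~M. Gonz\'alez and R.~Monneau. Slow motion of particle systems as a limit of a reaction-diffusion equation with half-Laplacian in dimension one. {\em Discrete Contin. Dyn. Syst.}, 32:1255--1286, 2012.

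\bibitem{GZD} C.~Gui, J.~Zhang, and Z.~Du. Periodic solutions of a semilinear elliptic equation with a fractional Laplacian. {\em J. Fixed Point Theory Appl.}, 19:363--373, 2017.

\bibitem{HLR} M.~Hairer, K.~L\^e, and T.~Rosati. The Allen-Cahn equation with generic initial datum. {\em Probab. Theory Related Fields}, 186:957--998, 2023.

\bibitem{HP} E.~Hasani and S.~Patrizi. Interacting fronts in the strongly nonlocal Allen-Cahn equation. arXiv:2609.35666.

\bibitem{H} M.~W. Hirsch. Stability and convergence in strongly monotone dynamical systems. {\em J. Reine Angew. Math.}, 383:1--53, 1988.

\bibitem{KO} R.~V. Kohn and F.~Otto. Upper bounds on coarsening rates. {\em Comm. Math. Phys.}, 229:375--395, 2002.

\bibitem{LC} B.~P. Lee and J.~L. Cardy. Phase ordering in one-dimensional systems with long-range interactions. {\em Phys. Rev. E}, 48:2452--2465, 1993.

\bibitem{MP} P.~van Meurs and S.~Patrizi. Discrete dislocation dynamics with annihilation as the limit of the Peierls-Nabarro model in one dimension. {\em SIAM J. Math. Anal.}, 56, 2024.

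\bibitem{NNS} S.~Nanda, C.~M. Newman, and D.~L. Stein. Dynamics of Ising spin systems at zero temperature. In {\em On Dobrushin's way}, pages 183--194. Amer. Math. Soc., 2000.

\bibitem{PV} S.~Patrizi and E.~Valdinoci. Crystal dislocations with different orientations and collisions. {\em Arch. Ration. Mech. Anal.}, 217:231--261, 2015.

\bibitem{RB} A.~D. Rutenberg and A.~J. Bray. Phase-ordering kinetics of one-dimensional nonconserved scalar systems. {\em Phys. Rev. E}, 50:1900--1911, 1994.

\end{thebibliography}
\end{document}
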